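\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\Dev{\mathsf{Dev}}
\def\Aff{\mathsf{Aff}}
\def\SL{\mathsf{SL}}
\def\PSL{\mathsf{PSL}}
\def\GL{\mathsf{GL}}
\def\OO{\mathsf{O}}
\def\Lu{\mathsf{L}_{\mathsf u}}
\def\cd{\operatorname{cd}}
\def\vol{\operatorname{vol}}
\def\s{\mathfrak{s}}
\def\n{\mathfrak{n}}

\begin{document}

\title[Lorentzian flags and Kleinian affine manifolds]{On completeness of Lorentzian flag structures,\\ and Kleinian affine manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Markus conjecture in two settings. In the first, the linear holonomy of a compact affine manifold preserves a flag whose quotients are all Euclidean, except for one which is Lorentzian. We show that the manifold is complete, with no assumption on its developing map or its fundamental group. This contains both Carri\`ere's theorem and Fried's distality theorem, and answers a question of Hanounah and Mehidi. In the second, the manifold is Kleinian and has parallel volume. We show that it is complete whenever the Zariski closure of its holonomy has no simple factor of real rank at least $2$. The radical, the number of simple factors and the representation are arbitrary. As applications, a compact flat manifold of index $2$ with a null Killing field is complete, and we determine the algebraic affine geometries for which all foliated structures on compact manifolds have complete leaves.
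\medskip

\noindent\textbf{Mathematics Subject Classification:} 57M50, 53C50, 22E40, 53C12.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a compact connected affine manifold modeled on $E=\R^n$, with developing map $\Dev:\widetilde M\to E$ and holonomy group $\Gamma\subset\Aff(E)$. It is geodesically complete exactly when $\Dev$ is a diffeomorphism. Which conditions on the linear part of $\Gamma$ force this? The Markus conjecture proposes that it is enough for $M$ to have parallel volume, that is, for $\Gamma$ to preserve the Lebesgue measure.

Two classical theorems confirm this for quite different reasons. Fried \cite{Fried} treats \emph{distal} holonomy, which preserves a flag and a Euclidean metric on each of its quotients. Carri\`ere \cite{Car} treats holonomy of \emph{discompacity one}, for which at most one axis of an ellipsoid can collapse. The main example is that of flat Lorentzian manifolds. In higher discompacity, much of the progress concerns \emph{Kleinian} manifolds, those for which $\Dev$ is injective. We consider both the general and the Kleinian problem.

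\subsection{Lorentzian flag geometries.}
In their work on foliated structures, Hanounah and Mehidi \cite{HM} introduce the group
$$\Lu(m,1)=\left\{\begin{pmatrix}1&\alpha^\top\\0&A\end{pmatrix}\ \Big|\ \alpha\in\R^{m+1},\ A\in\OO(m,1)\right\}\ltimes\R^{m+2},$$
which gives the geometry of the lightlike leaves of a pp-wave of index $2$. It is not distal and its discompacity is $2$, so neither theorem applies. They leave open the completeness of compact $(\Lu(m,1),\R^{m+2})$-manifolds. For the dual group $\Lu^*(m,1)$, which has the transposed linear part, they obtain completeness when the fundamental group is virtually solvable. Both groups belong to the following class.

\begin{definition}[\textbf{Lorentzian flag}]
A subgroup of $\GL(E)$ preserves a \emph{Lorentzian flag} if it preserves a flag $0=E_0\subset E_1\subset\dots\subset E_r=E$ and a quadratic form $q_j$ on each $E_j/E_{j-1}$, where all the $q_j$ are positive definite, except for at most one, of signature $(m,1)$.
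\end{definition}

The Lorentzian quotient may sit anywhere in the flag. The off-diagonal blocks are unrestricted, so the discompacity can be arbitrarily large.

\begin{theorem}\label{thm:flag}
A compact affine manifold whose linear holonomy preserves a Lorentzian flag is complete, and its fundamental group is virtually polycyclic.
\end{theorem}

When $r=1$ this is Carri\`ere's theorem together with that of Goldman and Kamishima \cite{GK}. When no quotient is Lorentzian, the completeness is Fried's theorem. We get the following consequences.

\begin{corollary}\label{cor:Lu}
Compact $(\Lu(m,1),\R^{m+2})$-manifolds and compact $(\Lu^*(m,1),\R^{m+2})$-manifolds are complete.
\end{corollary}

\begin{corollary}[\textbf{Killing fields in index $2$}]\label{cor:Killing}
Let $M$ be a compact flat manifold of signature $(m,2)$, $m\geq2$. If $M$ has a non-zero Killing field which is null or timelike, then $M$ is complete. In signature $(2,2)$, any non-zero Killing field suffices.
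\end{corollary}

A three-dimensional geometry of this type is treated in \cite[Theorem 1.8]{Han} under the Kleinian assumption. A preprint of Alexandre \cite[Theorem 2.3]{Ale} states completeness when the holonomy is unipotent on a subspace and has discompacity one on the quotient, which would include $\Lu(m,1)$. Its proof runs Carri\`ere's argument with balls saturated along that subspace, and needs a compact segment to meet only finitely many of them. We do not see how to justify this step, and we do not use that statement.

\subsection{Kleinian completeness.}
We prove Theorem \ref{thm:flag} by first showing that $M$ is Kleinian. Completeness then comes from our second result, which has a much wider range.

\begin{theorem}\label{thm:Klein}
Let $\Omega\subset E$ be a non-empty connected open set, and let $\Gamma\subset\Aff(E)$ be a volume preserving group acting freely, properly discontinuously and cocompactly on $\Omega$. Assume that the Zariski closure of $\Gamma$ has no simple factor of real rank at least $2$. Then $\Omega=E$, and $\Gamma$ is virtually polycyclic.
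\end{theorem}

A simple subalgebra of a Lie algebra embeds in one of its simple factors. So the hypothesis holds as soon as the linear holonomy lies in \emph{some} algebraic group whose simple factors have real rank at most $1$.

Tholozan \cite{Tho} proved Kleinian completeness for the standard representations of $\mathsf{SU}(m,1)$ and $\mathsf{SO}(3,\mathbb C)$. Diaf, Galiay and Hanounah proved it for flat metrics of signature $(2,2)$ \cite{DGH1}. They then proved it for virtually solvable holonomy, and for linear holonomy in a semisimple group of real rank one \cite{DGH2}. Theorem \ref{thm:Klein} contains all these results; recall that $\mathfrak{so}(2,2)=\mathfrak{sl}_2(\R)\oplus\mathfrak{sl}_2(\R)$. It also covers all products of rank one groups, in all representations, and all their unimodular extensions by solvable groups.

When $\Omega=E$ is assumed, the second conclusion is the case of the Auslander conjecture due to Tomanov \cite{Tom} and Soifer \cite{Soi}; see also \cite{FG,GK,GM}. We borrow from these works the comparison between the cohomological dimension of $\Gamma$ and the dimension of a symmetric space. The difficulty here is that $\Omega$ need not be a union of orbits of the solvable part, so properness does not pass to the space of orbits. We use the invariant volume to show that one orbit downstairs is still proper, and this turns out to be enough.

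\subsection{$(G,X)$-foliated completeness.}
Following \cite{HM}, a $(G,X)$-foliated manifold carries a foliation whose leaves have $(G,X)$-structures varying continuously. The problem raised there is to decide when compactness of the ambient manifold makes the leaves complete. For algebraic affine geometries the answer is as follows.

\begin{theorem}\label{thm:fol}
Let $Q\subset\GL(E)$ be a real algebraic group and $G=Q\ltimes E$. The leaves of every compact $(G,E)$-foliated manifold are complete if and only if $Q$ is distal.
\end{theorem}

The ``if'' part is a foliated form of Fried's theorem, of which two cases are proved in \cite{HM}. The ``only if'' part shows that Theorem \ref{thm:flag} cannot be proved by a purely leafwise argument.

We do not settle the completeness of compact flat manifolds of index $2$ in general, nor the Kleinian problem in the presence of a simple factor of higher rank.
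\medskip

\paragraph{\textbf{Organization of the paper}}
Section \ref{sec:inj} shows that Lorentzian flag structures are Kleinian. Section \ref{sec:red} reduces the Kleinian problem to an inequality between dimensions, with no assumption on the rank. Section \ref{sec:rank} proves Theorem \ref{thm:Klein}. Theorems \ref{thm:flag} and \ref{thm:fol} and the corollaries are deduced in Section \ref{sec:app}.

\section{Lorentzian flag geometries: injectivity of the developing map}\label{sec:inj}

\subsection{A retraction lemma}
The following lemma replaces Hermann's theorem on Riemannian submersions \cite{Her}, which is the tool used in \cite{HM} for Euclidean quotients.

\begin{lemma}\label{lem:retract}
Let $F$ be a non-empty connected space, $Z$ a Euclidean space and $p:F\to Z$ a continuous map. Let $B$ be a closed ball of radius $\epsilon>0$ centered at $0\in Z$. Assume that there is a continuous map $\sigma:F\times B\to F$ such that
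$$\sigma(z,0)=z,\qquad p(\sigma(z,w))=p(z)+w.$$
Then every fiber of $p$ is non-empty and connected.
\end{lemma}

\begin{proof}
Fix $w_0\in Z$, let $\beta:Z\to B$ be the nearest point projection, and put $\phi(z)=\sigma(z,\beta(w_0-p(z)))$. This map fixes $p^{-1}(w_0)$ pointwise, and $\phi^j(z)\in p^{-1}(w_0)$ as soon as $j\epsilon\geq|p(z)-w_0|$. So the sequence $\phi^j$ is eventually constant on a neighborhood of each point. Its limit is a continuous retraction of $F$ onto $p^{-1}(w_0)$.
\end{proof}

\subsection{The developing map}

\begin{proposition}\label{prop:inj}
Let $M$ be a compact affine manifold whose linear holonomy preserves a Lorentzian flag. Then $\Dev$ is injective. If all the $q_j$ are positive definite, it is bijective.
\end{proposition}

\begin{proof}
Let $q_k$ be the Lorentzian form, if there is one. Fix $e\in E_k$ whose class satisfies $q_k(e)=-1$, and put $E'=E_{k-1}+\R e$. The subspace $E'$ need not be invariant under the holonomy. Give $E_k/E'$ the Euclidean norm of $e^\perp\subset E_k/E_{k-1}$. Call a pair of subspaces $(A',A)$ \emph{good} if it is $(E',E_k)$, or $(E_{j-1},E_j)$ with $j\neq k$. In both cases $A/A'$ is a Euclidean space.
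\smallskip

\noindent\textbf{Step 1 (uniform lifts).}
The flag defines parallel subbundles $\mathcal E_j\subset TM$. Choose complements $\mathcal E_j=\mathcal E_{j-1}\oplus\mathcal C_j$, so that $\mathcal C_j$ carries the form $q_j$. Choose a spacelike subbundle $\mathcal C_k^+\subset\mathcal C_k$ of corank one. Let $h$ be a Riemannian metric on $M$ which equals $q_j$ on $\mathcal C_j$ for $j\ne k$, and equals $q_k$ on $\mathcal C_k^+$. By compactness, there is $\epsilon>0$ such that the affine exponential map is defined on all vectors of $h$-norm at most $\epsilon$. Lift these objects to $\widetilde M$.

For $j\neq k$, the differential $d_z\Dev$ induces an isometry from the fiber of $\mathcal C_j$ to $E_j/E_{j-1}$. For $v\in\mathcal C_k^+$, write the class of $d_z\Dev(v)$ as $w+te$ with $w\perp e$. Then
$$|v|_h^2=|w|^2-t^2\leq|w|^2.$$
Hence $d_z\Dev$ induces an isomorphism from the fiber of $\mathcal C_k^+$ to $E_k/E'$ which does not decrease lengths. For each good pair, the inverse isomorphisms give linear maps $s_z:A/A'\to T_z\widetilde M$ of norm at most $1$, depending continuously on $z$.
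\smallskip

\noindent\textbf{Step 2 (descending the flag).}
For a subspace $A\subset E$, call \emph{$A$-leaf} a connected component of a set $\Dev^{-1}(x+A)$. Let $(A',A)$ be a good pair and $F$ an $A$-leaf over $x+A$. Put
$$p(z)=\Dev(z)-x \bmod A',\qquad \sigma(z,w)=\exp_z(s_z(w))\quad\text{for }|w|\leq\epsilon.$$
The geodesic defining $\sigma(z,w)$ stays in $F$, so Lemma \ref{lem:retract} applies. Thus $F$ contains exactly one $A'$-leaf over each coset of $A'$ in $x+A$. Applying this to successive good pairs, we obtain:
\begin{enumerate}
\item[(a)] for each $x\in E$, the set $\Dev^{-1}(x+E')$ is connected;
\item[(b)] each $E_{k-1}$-leaf is mapped bijectively onto a coset of $E_{k-1}$.
\end{enumerate}
If there is no Lorentzian quotient, the descent goes from $E$ to $0$, and $\Dev$ is bijective.
\smallskip

\noindent\textbf{Step 3 (the timelike direction).}
By (b), the constant vector fields parallel to $E_{k-1}$ pull back to complete commuting fields. They define an action of $E_{k-1}$ on $\widetilde M$ for which $\Dev$ is equivariant. This action identifies $\Dev^{-1}(x+E')$ with $E_{k-1}\times J$, where $J=\Dev^{-1}(x+\R e)$. By (a), $J$ is a connected one-dimensional manifold. It is immersed in a line by $\Dev$, hence embedded. So $\Dev$ is injective over each coset of $E'$, and therefore injective.
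\end{proof}

\section{Kleinian completeness: reduction to the semisimple part}\label{sec:red}

\subsection{Prerequisites}
We write $\cd$ for the cohomological dimension over $\R$. It is subadditive in extensions, and unchanged on passing to a subgroup of finite index. If $\Lambda$ is a discrete subgroup of a connected Lie group $P$ with maximal compact subgroup $K$, then $\cd\Lambda\leq\dim P/K$, and equality forces $\Lambda$ to be cocompact. We also use the following four facts.

\begin{fact}[Goldman--Hirsch \cite{GH}]\label{fact:GH}
Let $\Gamma$ be the holonomy group of a compact affine $n$-manifold with a parallel volume form. Then the Zariski closure of $\Gamma$ acts transitively on $E$. Moreover $\cd\Gamma\geq n$.
\end{fact}

The second assertion holds because the invariant volume form of the contractible space $E$ defines a class in $H^n(\Gamma;\R)$, whose pullback is the volume class of the manifold.

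\begin{fact}[Auslander {\cite[Theorem 8.24]{Rag}}, Milnor {\cite[Lemma 2.2]{Mil}}]\label{fact:AM}
Let $\varphi:G\to S$ be a surjective homomorphism from a connected Lie group to a centerless semisimple group without compact factors. Assume that $\ker\varphi$ is compact modulo the solvable radical of $G$. If $\Gamma\subset G$ is discrete and $\varphi(\Gamma)$ is Zariski dense, then $\varphi(\Gamma)$ is discrete and $\Gamma\cap\ker\varphi$ is virtually polycyclic.
\end{fact}

Indeed, by Auslander's theorem the closure of $\varphi(\Gamma)$ has a solvable identity component, which is normal by Zariski density, hence trivial. Milnor's lemma says that discrete subgroups of amenable Lie groups with finitely many components are virtually polycyclic.

\begin{fact}[Fried--Goldman {\cite[\S1.6]{FG}}]\label{fact:hull}
Let $\Gamma_0\subset\Aff(E)$ be discrete and virtually polycyclic, and let $H$ be the identity component of its Zariski closure. There is a closed connected Zariski dense subgroup $P\subset H$ such that $\Gamma_0\cap P$ is cocompact in $P$ and has finite index in $\Gamma_0$.
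\end{fact}

\begin{fact}[Margulis {\cite[Theorem IX.6.15]{Mar}}]\label{fact:Mar}
Let $\Delta$ be an irreducible lattice in a connected centerless semisimple group without compact factors, of real rank at least $2$. The image of any real linear representation of $\Delta$ has semisimple Zariski closure.
\end{fact}

\subsection{The solvable part}
Let $\Omega$ and $\Gamma$ be as in Theorem \ref{thm:Klein}; the assumption on the rank is not used in this section. Identity components are taken in the usual topology. Let $G$ be the identity component of the Zariski closure of $\Gamma$. We replace $\Gamma$ by its finite index subgroup $\Gamma\cap G$. Then $G\subset\SL(E)\ltimes E$, and $G$ is transitive on $E$ by Fact \ref{fact:GH}.

Write $G=L\ltimes U$, with $U$ the unipotent radical and $L$ reductive. Recall that a reductive group of affine maps has a fixed point. Let $L_i$ be the non-compact simple factors of $L$, let $S_i$ be their adjoint groups, and let $\varphi_0:G\to\prod_i S_i$ be the natural projection. By the conjugacy of Levi subgroups, a closed normal subgroup of $G$ whose image contains $S_i$ contains $L_i$.

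Put $\Gamma_0=\Gamma\cap\ker\varphi_0$. This group is virtually polycyclic by Fact \ref{fact:AM}. It contains every normal virtually solvable subgroup of $\Gamma$, since $\varphi_0(\Gamma)$ is Zariski dense. Let $H$ and $P$ be given by Fact \ref{fact:hull}, and put $\Lambda=\Gamma_0\cap P$. The group $H$ is solvable and normal in $G$. We do not claim that $H$ or $P$ preserves $\Omega$.

\begin{lemma}\label{lem:P}
For every $z\in E$, we have $Pz=Hz$, and the stabilizer $P_z$ is compact.
\end{lemma}

\begin{proof}
Write $H=T\ltimes U_H$, with $U_H$ unipotent and $T$ the identity component of any maximal algebraic torus. Since $P$ is connected and Zariski dense, it contains $[H,H]$, by Chevalley's theorem on algebraic hulls. In particular $P$ is normal in $H$. Its image in the vector group $H/T[H,H]$ is a connected Zariski dense subgroup, hence the whole group. So $H=PT$.

The group $T$ fixes a point. As $G$ is transitive and normalizes $H$, every stabilizer $H_z$ contains such a group $T$. This gives $Pz=Hz$.

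Now let $x\in\Omega$. The next argument is a variant of the recurrence argument of \cite[Proposition C]{DGH2}. Choose a compact neighborhood $\mathcal O$ of the identity in $P$ with $\mathcal Ox\subset\Omega$. The set
$$\Phi=\{\lambda\in\Lambda\mid\lambda\mathcal Ox\cap\mathcal Ox\neq\emptyset\}$$
is finite. If $a,b\in P_x$ and $\lambda ua=vb$ with $\lambda\in\Lambda$ and $u,v\in\mathcal O$, then $\lambda ux=vx$. So $\lambda\in\Phi$, and $ba^{-1}$ lies in the compact set $\mathcal O^{-1}\Phi\mathcal O$. If $P_x$ were not compact, we could therefore find infinitely many $a_j\in P_x$ such that the sets $\Lambda\mathcal Oa_j$ are disjoint. They all have the same positive measure for the finite invariant measure of $\Lambda\backslash P$, which is impossible. Thus $P_x$ is compact.

Take $T\subset H_x$. Then $H_x=P_xT$, so the unipotent group $(U_H)_x\cong H_x/T$ is compact, hence trivial. Thus $H_x=T$. For any $z\in E$, the stabilizer $H_z$ is conjugate to $T$ in $G$. It is then conjugate to $T$ in $H$, as all maximal tori of $H$ are conjugate. Since $P$ is normal in $H$, the group $P_z$ is conjugate to $P_x$.
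\end{proof}

\subsection{The space of orbits}
For $o\in E$, the subgroup $HG_o$ is semialgebraic, hence closed. So the space of $H$-orbits is a connected manifold $Y=G/HG_o$, and the projection $\pi:E\to Y$ is a $G$-equivariant submersion. The group $\Gamma_0$ acts on $Y$ through a finite group. By Lemma \ref{lem:P}, $\Lambda$ acts properly and cocompactly on each fiber of $\pi$, and
\begin{equation}\label{eq:cd0}
\cd\Gamma_0=\cd\Lambda\leq\dim P/P_o=n-\dim Y.
\end{equation}

\begin{lemma}[\textbf{A proper orbit}]\label{lem:orbit}
There is a point $y\in Y$ such that, for every compact set $C\subset Y$, the set $\{\gamma\in\Gamma\mid\gamma y\in C\}$ is contained in finitely many cosets of $\Gamma_0$.
\end{lemma}

\begin{proof}
Given $C$, choose a compact subset of $E$ whose projection contains $C$. The fibers of $\pi$ are $P$-orbits and $\Lambda$ is cocompact in $P$, so there is a compact set $K\subset E$ with $\pi^{-1}(C)\subset\Lambda K$. Let $O\subset\Omega$ be a non-empty open set whose $\Gamma$-translates are pairwise disjoint. Since $\Gamma$ preserves the volume,
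$$\int_O\#\{\gamma\in\Gamma\mid\gamma x\in K\}\,dx=\sum_{\gamma\in\Gamma}\vol(\gamma O\cap K)\leq\vol(K).$$
So for almost every $x\in O$, only finitely many elements of $\Gamma$ send $x$ into $K$. If $\gamma\pi(x)\in C$, the coset $\Lambda\gamma$ contains one of them. Apply this to a countable exhaustion of $Y$, and take $y=\pi(x)$ with $x$ outside the exceptional null sets.
\end{proof}

Let $S$ be the product of those $S_i$ for which $L_i$ acts non-trivially on $Y$. Let $X$ be its Riemannian symmetric space, $\varphi:G\to S$ the projection, and $\Delta=\varphi(\Gamma)$.

\begin{proposition}\label{prop:red}
The group $\Delta$ is discrete in $S$, the kernel of $\Gamma\to\Delta$ is $\Gamma_0$, and
\begin{equation}\label{eq:main}
\dim Y\leq\cd\Delta\leq\dim X.
\end{equation}
If $S$ is trivial, then $\Omega=E$ and $\Gamma$ is virtually polycyclic.
\end{proposition}

\begin{proof}
Let $N$ be the kernel of the action of $G$ on $Y$. The normal subgroup $\varphi(N)$ contains no simple factor of $S$, so it is trivial. The induced map $G/N\to S$ has as its kernel a quotient of $\ker\varphi_0$, since $N$ contains the other $L_i$. So it satisfies the hypothesis of Fact \ref{fact:AM}.

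By Lemma \ref{lem:orbit}, the image of $\Gamma$ in $G/N$ is discrete, and $\Gamma\cap N$ lies in finitely many cosets of $\Gamma_0$. Fact \ref{fact:AM} now shows that $\Delta$ is discrete and that $\Gamma\cap\ker\varphi$ is virtually polycyclic. This normal subgroup contains $\Gamma_0$, so it equals $\Gamma_0$. Fact \ref{fact:GH} and \eqref{eq:cd0} give
$$n\leq\cd\Gamma\leq\cd\Gamma_0+\cd\Delta\leq n-\dim Y+\cd\Delta,$$
and \eqref{eq:main} follows.

If $S$ is trivial, then $Y$ is a point and $\Gamma=\Gamma_0$. By Lemma \ref{lem:P}, $\Gamma$ acts properly on all of $E$. So $\Gamma\backslash\Omega$ is a compact open subset of the connected Hausdorff space $\Gamma\backslash E$, and $\Omega=E$.
\end{proof}

\section{Kleinian completeness: simple factors of rank one}\label{sec:rank}

\subsection{Two lemmas}
The first lemma will reverse the inequality \eqref{eq:main}; estimates of this kind underlie \cite{Tom,Soi}. The second will exclude the case of equality.

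\begin{lemma}\label{lem:dim}
Let $\s=\bigoplus_i\s_i$ be a sum of simple Lie algebras of real rank one, and let $d_i$ be the dimension of the symmetric space of $\s_i$. Let $W$ be a faithful real representation of $\s$. Then $\dim W\geq\sum_i d_i$.

If equality holds, then any non-zero submodule on which all factors other than $\s_1$ act trivially is the standard module $\R^2$ of $\s_1=\mathfrak{sl}_2(\R)$.
\end{lemma}

\begin{proof}
Write $\s_i=\bar\n_i\oplus\mathfrak m_i\oplus\mathfrak a_i\oplus\n_i$ for the restricted root decomposition, so that $\dim\bar\n_i=d_i-1$.

Assume first that $W$ is irreducible and that there are $k\geq1$ factors. Let $v\ne0$ be a vector killed by all the $\n_i$, of weight $\lambda=(\lambda_1,\dots,\lambda_k)$ for $\bigoplus_i\mathfrak a_i$. Each root vector of $\bar\n_i$ belongs to an $\mathfrak{sl}_2$-triple for which $v$ is a highest weight vector. If $\lambda_i=0$, then $\s_i$ kills $v$, and hence all of $W$. So $\lambda_i>0$, and no non-zero root vector of $\bar\n_i$ kills $v$. Thus $\dim\bar\n_iv=d_i-1$.

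The weights of $\bar\n_iv$ differ from $\lambda$ in the $i$-th coordinate only. By Weyl symmetry, $W$ has $2^k-k-1$ further weights, obtained by changing the signs of at least two coordinates of $\lambda$. Hence
$$\dim W\geq1+\sum_i(d_i-1)+2^k-k-1=\sum_id_i+2^k-2k\geq\sum_id_i.$$

In general, apply this to each non-trivial irreducible summand and the factors that act on it. This proves the inequality. Equality requires that no summand be trivial, that each factor act on exactly one summand, and that equality hold for every summand. So a submodule $W_1$ as in the statement is irreducible of dimension $d_1$, and $W_1=\R v\oplus\bar\n_1v$.

The orbit of the line $\R v$ in the projective space of $W_1$ is then open. It is also compact, since this line is the highest weight space. So it is the whole projective space. The annihilator of $v$ is $\mathfrak m_1\oplus\n_1$, whose elements have purely imaginary eigenvalues. Hence $\mathfrak a_1$ kills no non-zero vector, and $0$ is not a weight.

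If $\alpha$ is the simple root, the weights of $W_1$ are $\lambda_1$, $\lambda_1-\alpha$, and also $\lambda_1-2\alpha$ when $2\alpha$ is a root. They are symmetric about $0$ with their multiplicities. So $2\alpha$ is not a root, and $\lambda_1-\alpha=-\lambda_1$ has multiplicity one. Thus $\dim W_1=2$ and $\s_1=\mathfrak{sl}_2(\R)$.
\end{proof}

\begin{lemma}\label{lem:plane}
Let $\Sigma\subset\SL_2(\R)\ltimes\R^2$ be a group whose projection to $\PSL_2(\R)$ has finite kernel and has a cocompact lattice as its image. For every $y\in\R^2$, infinitely many elements of $\Sigma$ send $y$ into one bounded set.
\end{lemma}

\begin{proof}
A partition of unity gives a smooth $\Sigma$-equivariant map from the hyperbolic plane to $\R^2$. Pull it back to a map $s:\SL_2(\R)\to\R^2$, so that $s(-g)=s(g)$. Put
$$\tau(g)=g^{-1}(y-s(g))=(\tau_1(g),\tau_2(g)).$$
Let $a_t=\operatorname{diag}(e^t,e^{-t})$ and let $r_\theta$ be the rotation by $\theta$. The function $g\mapsto g^{-1}\frac{d}{dt}\big|_{t=0}s(ga_t)$ is $\Sigma$-invariant, hence bounded. Therefore
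$$\tfrac{d}{dt}\tau_1(r_\theta a_t)=-\tau_1(r_\theta a_t)+O(1),$$
and $\tau_1(r_\theta a_t)$ is bounded uniformly in $\theta$ and $t\geq0$.

On the other hand, $\tau(-g)=-\tau(g)$. So for each $t$ there is an angle $\theta$ with $\tau_2(r_\theta a_t)=0$. We obtain a divergent sequence $g_j$ along which $\tau$ is bounded. Write $g_j=\ell_jc_j$, where $c_j$ is bounded and $\ell_j$ is the linear part of some $\gamma_j\in\Sigma$. Then $\tau(g_j)=c_j^{-1}(\gamma_j^{-1}y-s(c_j))$, so the sequence $\gamma_j^{-1}y$ is bounded.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Klein}}
We keep the notation of Section \ref{sec:red}. By Proposition \ref{prop:red}, it is enough to show that $S$ is trivial. Assume that it is not. Let $y$ be the point of Lemma \ref{lem:orbit}. After conjugating $L$, we may assume that $L$ fixes $y$. Put $W=T_yY$.
\smallskip

\noindent\textbf{Step 1 ($\Delta$ is a cocompact lattice).}
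Let $S_i$ be a factor of $S$. Choose an $L_i$-invariant complement $\mathfrak w$ of the isotropy algebra of $y$. If $L_i$ acted trivially on $W\cong\mathfrak w$, it would fix the neighborhood $\exp(\mathfrak w)y$ pointwise, and then all of $Y$ by analyticity. So $W$ is a faithful representation of the Lie algebra of $S$, and Lemma \ref{lem:dim} gives $\dim Y\geq\dim X$. By \eqref{eq:main}, equality holds in Lemma \ref{lem:dim} and $\cd\Delta=\dim X$. Thus $\Delta$ is a cocompact lattice in $S$.
\smallskip

\noindent\textbf{Step 2 (its irreducible factors have rank one).}
There is a decomposition $S=\prod_jS^{(j)}$ such that each $\Delta_j=\Delta\cap S^{(j)}$ is an irreducible cocompact lattice in $S^{(j)}$ \cite[Theorem 5.22]{Rag}. Let $\Gamma_j\subset\Gamma$ be the preimage of $\Delta_j$, and $G_j$ the identity component of its Zariski closure. Then $G_j$ is normal in $G$ and contains $H$. By Borel's density theorem it maps onto $S^{(j)}$, so it contains the corresponding groups $L_i$. For $j\neq l$ we have $[\Gamma_j,\Gamma_l]\subset\Gamma_0$, hence $[G_j,G_l]\subset H$. So the actions of $G_j$ and $G_l$ on $Y$ commute.

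The group $G_j$ is normal in the transitive group $G$ and acts non-trivially on $Y$. It therefore has no fixed point in $Y$.

Suppose that $S^{(j)}$ has real rank at least $2$. The group $\Delta_j=\Gamma_j/\Gamma_0$ is Zariski dense in the quotient of the Zariski closure of $\Gamma_j$ by that of $\Gamma_0$. By Fact \ref{fact:Mar}, $G_j/H$ is semisimple. So $G_j$ is the product of $H$ with a semisimple subgroup, which fixes a point of $E$. Then $G_j$ fixes a point of $Y$, a contradiction. Hence every $S^{(j)}$ is a single factor, and we may write $S^{(j)}=S_j$.
\smallskip

\noindent\textbf{Step 3 (an invariant affine plane).}
Let $Y_1=G_1y$ and $W_1=T_yY_1$. This is a non-zero $L$-submodule of $W$. If $S_j$ is a factor of $S$ with $j\neq1$, then $L_j$ fixes $y$ and commutes with $G_1$ on $Y$, so it fixes $Y_1$ pointwise. By the equality case of Lemma \ref{lem:dim}, $S_1=\PSL_2(\R)$ and $W_1=\R^2$ is the standard module.

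We have $G_1=(G_1\cap L)U_1$ with $U_1=G_1\cap U$, so $U_1$ is transitive on $Y_1$. The stabilizer $U_1'$ of $y$ in $U_1$ is semialgebraic, hence connected. As $U_1$ is nilpotent, the normalizer of $U_1'$ in $U_1$ has larger dimension than $U_1'$. It is $L$-invariant and $W_1$ is irreducible, so $U_1'$ is normal in $U_1$. The quotient is nilpotent of dimension $2$, hence a vector group.

Thus $Y_1$ is an affine plane, on which $U_1$ acts by translations and $G_1$ by affine maps. The linear part is the adjoint action on the Lie algebra of $U_1/U_1'$. Modulo scalars, it is the projection $G_1\to S_1$.
\smallskip

\noindent\textbf{Step 4 ($G_1$ preserves the area of $Y_1$).}
Let $\gamma\in\Gamma$ fix a point $y'\in Y$, with Jacobian $c$ at that point. The volume of $E$ and a density on $T_{y'}Y$ induce an $H$-invariant volume on the fiber $\pi^{-1}(y')$, which $\gamma$ multiplies by $|c|^{-1}$. The group $\Gamma_0\cap H$ acts properly and cocompactly on this fiber, and $\gamma$ normalizes it. So $\gamma$ preserves the finite volume of the quotient, and $|c|=1$.

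Now let $\gamma\in\Gamma_1\cap G_1$ have a linear part on $Y_1$ without eigenvalue $1$. It fixes a point $y'\in Y_1$. The orbits of the normal subgroup $G_1$ are the fibers of a fibration of $Y$, and $\gamma$ preserves each of them. So $\gamma$ acts trivially on $T_{y'}Y/T_{y'}Y_1$, and its determinant on $Y_1$ is $\pm1$. Such elements $\gamma$ are Zariski dense in the connected group $G_1$. Hence $G_1$ acts on $Y_1$ through $\SL_2(\R)\ltimes\R^2$.
\smallskip

\noindent\textbf{Conclusion.}
Let $\Sigma$ be the group of affine maps of $Y_1$ induced by $\Gamma_1\cap G_1$. Its image in $\PSL_2(\R)$ has finite index in $\Delta_1$. The kernel comes from $\Gamma_0$, so it is finite. By Lemma \ref{lem:plane}, infinitely many elements of $\Sigma$ send $y$ into one compact subset of $Y_1$. Each coset of $\Gamma_0$ induces only finitely many transformations of $Y$, so this contradicts Lemma \ref{lem:orbit}. \qed

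\section{Applications}\label{sec:app}

\subsection{Lorentzian flag structures}

\begin{proof}[Proof of Theorem \ref{thm:flag}]
By Proposition \ref{prop:inj}, $\Dev$ identifies $\widetilde M$ with an open set $\Omega\subset E$. The holonomy representation is then faithful, and $\Gamma$ acts freely, properly discontinuously and cocompactly on $\Omega$. The group preserving the flag and the forms $q_j$ is the extension of $\prod_j\OO(q_j)$ by a unipotent group. It preserves the volume, and its simple factors have real rank at most $1$. Theorem \ref{thm:Klein} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Lu}]
The group $\Lu(m,1)$ fixes a vector and preserves a Lorentzian form on the quotient by it. The group $\Lu^*(m,1)$ fixes a linear form and preserves a Lorentzian form on its kernel. Both preserve a Lorentzian flag.
\end{proof}

\subsection{Null Killing fields}

\begin{proof}[Proof of Corollary \ref{cor:Killing}]
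The Killing field develops to a field $V(x)=Ax+b$ on $\R^{m,2}$, with $A$ skew-symmetric. It is invariant under the holonomy group, hence under its Zariski closure. This closure is transitive by Fact \ref{fact:GH}, applied to an orientable cover. So $V$ has no zero and has constant norm. The second property means that $I=\operatorname{im}A$ is totally isotropic and that $b\in I^\perp$. The first means that $b\notin I$.

Suppose that $A\neq0$. Its rank is even, so $I$ is a maximal isotropic plane and $I^\perp/I$ is positive definite. Then $V$ is spacelike and $m>2$, which is excluded in both cases of the statement. So $V=b$ is parallel.

If $b$ is null, then $\R b\subset b^\perp\subset\R^{m,2}$ is a Lorentzian flag. If $b$ is timelike, or if $b$ is spacelike and $m=2$, then $\R b\subset\R^{m,2}$ is a Lorentzian flag, after changing the sign of the forms where necessary. We conclude by Theorem \ref{thm:flag}.
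\end{proof}

\subsection{The foliated problem}

\begin{proof}[Proof of Theorem \ref{thm:fol}]
Assume that $Q$ is distal, and let $(M,\mathfrak F)$ be a compact $(G,E)$-foliated manifold. Step 1 of Proposition \ref{prop:inj} can be carried out on the bundle $T\mathfrak F$, with continuous complements and a continuous metric. Compactness of $M$ gives one $\epsilon$ valid on all leaves. Step 2, applied to the universal cover of a leaf, shows that its developing map is bijective.

Assume now that $Q$ is not distal. Its Levi subgroup is then non-compact, so $Q$ contains a non-trivial one-parameter group $a_t$ which is diagonalizable over $\R$. After reparametrization, there is an invariant decomposition $E=\R e\oplus E''$ with $a_te=e^te$. The group $B=\{a_t\}\ltimes E''\subset G$ acts simply transitively on the half-space $\R_{>0}e+E''$.

Embed $\Aff(E)$ in $\SL_{n+2}(\R)$, and let $\Lambda$ be a torsion-free cocompact lattice of the latter group \cite{Bor}. The right action of $B$ on $\Lambda\backslash\SL_{n+2}(\R)$ is locally free, so its orbits form a foliation. In flow boxes for this action, the changes of coordinates along the leaves are left translations of $B$. Composing with $b\mapsto b\cdot e$ gives a tangential $(G,E)$-structure. Every leaf develops onto a half-space, and is therefore incomplete.
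\end{proof}

\end{document}
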